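\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\proof}{\noindent Proof: }
\newcommand{\fin}{\hfill$\blacktriangleright$\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\Omega}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\Oc}{\mathcal O}
\newcommand{\vep}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\ove}{\overline}
\numberwithin{equation}{section}
\title{Extension of plurisubharmonic functions and\\ the Monge-Amp\`ere equation on Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

H. Behnke and K. Stein showed in 1949 that Runge's approximation theorem holds on every open Riemann surface ([Be-St]). As a consequence, every positive Radon measure on such a surface is the Laplacian of a subharmonic function, however fast it grows at infinity. Around 1956 P. Lax and B. Malgrange carried approximation and global solvability over to linear elliptic equations with the unique continuation property ([La], [Ma]).

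For nonlinear equations such results can fail completely. By the theorem of J\"orgens, Calabi and Pogorelov (see [Pog]), every convex solution of $\det D^2u=1$ on $\R^n$ is a quadratic polynomial. Most local solutions are therefore far from all entire ones.

S.-T. Yau solved the complex Monge-Amp\`ere equation on compact K\"ahler manifolds in 1978 ([Ya]). On open manifolds, the existence theorems known to us assume a symmetry or a condition at infinity. Tian and Yau treated complements of divisors ([Ti-Ya]). Stenzel and Bielawski treated invariant data on complexified symmetric spaces ([St], [Bie]). Measures of finite mass were studied by Cegrell on hyperconvex domains ([Ce 1]), and by Guedj and Zeriahi on $\C^n$ ([Gu-Ze]). For recent Liouville theorems under additional assumptions at infinity, see [Hu-Sh] and [Hu-Tu].

To pass from a bounded domain to the whole space one has to solve an extension problem. A plurisubharmonic function need not have a plurisubharmonic minorant defined on a larger domain, that is, a subextension ([El], [Be-Ta 2]). Cegrell, Ko\l odziej and Zeriahi proved in 2005 that functions of the class $\F^a$ have entire subextensions of logarithmic growth whose Monge-Amp\`ere measure, defined in a global sense, is the original measure extended by zero ([Ce-Ko-Ze], Theorem 5.3). Such a subextension need not be close to the given function, so the construction does not yield a convergent iteration.

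Here we prove that on a Stein manifold no condition at infinity is needed. Let $X$ be a Stein manifold of dimension $n\geq2$, let $\theta$ be any smooth closed real $(1,1)$-form and let $\mu$ be any smooth positive volume form on $X$. Then {\it the equation
\begin{equation}
(\theta+dd^cu)^n=\mu,\qquad \theta+dd^cu>0,
\label{eq:MA}
\end{equation}
has a smooth solution on all of $X$, and every solution defined near a holomorphically convex compact set is a $C^\infty$ limit on that set of global solutions} (Theorem 5.2). Thus the statement of the Calabi conjecture holds on every Stein manifold, in every cohomology class. In particular {\it a Stein manifold carries a Ricci-flat K\"ahler metric if and only if its first real Chern class vanishes} (Corollary 5.3). These metrics are not claimed to be complete, and in general they cannot be.

On a pseudoconvex domain of $\C^n$ we solve the equation for every positive Radon measure which vanishes on pluripolar sets (Theorem 6.3). We also show that this solvability characterizes pseudoconvex domains (Theorem 6.5). As far as we know, these results are new even on $\C^n$ itself.

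The article is arranged as follows.

Section 2 contains the known results that we use, and an estimate for the Dirichlet problem which does not depend on the size of the boundary values.

In section 3 we approximate a plurisubharmonic function by $N^{-1}\log|F|$, where $F$ has exactly $n$ holomorphic components, and we remove the unwanted zeros of $F$. The first step follows ideas of Bishop, Nivoche and Poletsky ([Bis], [Ni], [Pol]). The second is an elementary case of the Oka principle of Forster and Ramspott ([Fo-Ra]).

In section 4 we deduce an extension theorem on which the rest depends. A continuous plurisubharmonic function can be extended from a neighbourhood of a holomorphically convex compact set to all of $X$, with arbitrarily small Monge-Amp\`ere mass outside that set.

In section 5 we apply this to a compact set which fills a large domain up to a small measure. The extension is then an approximate solution in the sense of total variation. It may be very large, but the estimate of section 2 still allows us to correct it to an exact solution.

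Section 6 deals with general measures, with subextensions and with the converse.

\section{Plurisubharmonic functions on relatively compact domains of a Stein manifold}

Throughout, $X$ is a Stein manifold of dimension $n\geq2$, not necessarily connected, and $dd^c=\frac i\pi\partial\bar\partial$. The letter $\theta$ denotes a smooth closed real $(1,1)$-form, and $\theta_u:=\theta+dd^cu$. A function $u$ is $\theta$-psh if $u+\varphi$ is plurisubharmonic (psh) for every local potential $\varphi$ of $\theta$. If $u$ is also locally bounded, the measure $\theta_u^n$ is defined as in [Be-Ta 1]. A compact set is {\it holomorphically convex} if it is equal to its hull with respect to $\Oc(X)$. By an {\it exhaustion} we mean a smooth strictly psh exhaustion function of $X$. The $C^k$ norms refer to a fixed Riemannian metric.

Besides Cartan's theorems A and B, we use the following classical facts (see [H\"o], [Fo]).

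\medskip\noindent
(a) The holomorphic hull of a compact set coincides with its hull with respect to continuous psh functions. In particular the sets $\{\rho\leq c\}$ are holomorphically convex for every exhaustion $\rho$.

\noindent
(b) If $K$ is holomorphically convex and $U\supset K$ is open, there is an exhaustion $\rho$ with $\rho<0$ on $K$ and $\rho>0$ on $X\sm U$.

\noindent
(c) (Oka-Weil) A section of a coherent subsheaf of a holomorphic vector bundle, defined near a holomorphically convex compact set, is a uniform limit on that set of global sections of the subsheaf.

\noindent
(d) Every class in $H^2(X,\R)$ contains a closed real $(1,1)$-form. Every integral class is the Chern class of a holomorphic line bundle. Every exact real $(1,1)$-form is $dd^c$ of a smooth function.

\medskip
A {\it regular domain} is a nonempty set $\W=\{\rho<c\}$, where $\rho$ is an exhaustion and $c$ is a regular value. It has finitely many components, all smoothly bounded and strictly pseudoconvex. We put
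$$\rho_\W:=\frac{\rho-c}{c-\min\rho},\qquad dV:=(dd^c\rho_\W)^n,$$
so that $-1\leq\rho_\W<0$ on $\W$. We need two theorems on the Dirichlet problem in a regular domain.

\medskip\noindent
(D1) If $\mu$ is a smooth positive volume form on $\ove\W$ and $g\in C^\infty(\partial\W)$, then (\ref{eq:MA}) has a solution in $C^\infty(\ove\W)$ equal to $g$ on $\partial\W$. This is the theorem of [CKNS], in the form proved on manifolds in [Gu-Li] and [Bo]. The subsolution required there is $\tilde g+A\rho_\W$, with $\tilde g$ a smooth extension of $g$ and $A$ large.

\noindent
(D2) Let $\W\Subset\C^n$, let $\lambda$ be Lebesgue measure, let $0\leq f\in L^p(\W)$ with $p>1$, and let $g\in C(\partial\W)$. Then there is a psh function $v\in C(\ove\W)$ with $(dd^cv)^n=f\lambda$ and $v=g$ on $\partial\W$. If $g=0$, then $\sup|v|\leq C(\W,p)\|f\|_{L^p}^{1/n}$ ([Ko 2]).

\medskip
The first lemma is a simple variant of estimates of B\l ocki and Xing ([Bl 1], [Xi]). What matters for us is that its constant depends only on $\W$.

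\begin{lem}\label{lem:comp}
Let $a,b$ be bounded $\theta$-psh functions on a regular domain $\W$ with $\limsup_{x\to\partial\W}(a-b)\leq0$. Suppose that $\theta_b^n\leq\theta_a^n+\nu$ for a positive measure $\nu$. Then
$$\int_\W(a-b)^+\,dV\leq(V(\W)+1)\,\nu(\W)^{1/n}.$$
In particular $a\leq b$ if $\nu=0$.
\end{lem}
\proof For $0<s<t$ the set $A:=\{b+t-s<a+s\rho_\W\}$ is relatively compact in $\W$ and contains $\{a>b+t\}$. The comparison principle of [Be-Ta 1] gives
$$\int_A\theta_a^n+s^nV(A)\leq\int_A(\theta_a+s\,dd^c\rho_\W)^n\leq\int_A\theta_b^n\leq\int_A\theta_a^n+\nu(\W).$$
Letting $s\to t$ we get $V(\{a>b+t\})\leq\nu(\W)t^{-n}$. We integrate this in $t$ for $t\geq\nu(\W)^{1/n}$, and use the bound $V(\W)$ for smaller $t$. \fin

\begin{lem}\label{lem:small}
Let $\mu$ be a positive measure on $X$ with density in $L^p_{loc}$, $p>1$, and let $\W$ be a regular domain. For every $\vep>0$ there is $\eta>0$ with the following property. For each Borel set $A\subset\W$ with $\mu(A)<\eta$ there is a continuous psh function $w$ on $\W$ such that $-\vep\leq w\leq0$ and $(dd^cw)^n\geq{\bf 1}_A\mu$.
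\end{lem}
\proof Choose coordinate balls $B_i'\Subset B_i\Subset X$, $1\leq i\leq m$, such that the $B_i'$ cover $\ove\W$. Choose smooth functions $\chi_i\leq2$ on $\ove{B_i}$, equal to $2$ on $B_i'$ and to $-1$ near $\partial B_i$. Fix $C>0$ with $dd^c(\chi_i+C\rho_\W)\geq0$ for all $i$.

Let $w_i$ be the solution of $(dd^cw_i)^n={\bf 1}_A\mu$ in $B_i$ with zero boundary values. Fix $1<q<p$. By H\"older's inequality, the $L^q$ norm of the density of ${\bf 1}_A\mu$ tends to zero with $\mu(A)$. So, given $t>0$, (D2) yields $-t\leq w_i\leq0$ if $\eta$ is small.

Extend $g_i:=\max(w_i+t\chi_i,0)$ by zero outside $B_i$. Then $g_i+Ct\rho_\W$ is continuous and psh on $X$, and it equals $w_i+2t+Ct\rho_\W$ on $B_i'$. The function $w:=\sum_i(g_i+Ct\rho_\W-2t)$ therefore satisfies $(dd^cw)^n\geq{\bf 1}_A\mu$ and $-m(C+2)t\leq w\leq0$ on $\W$. \fin

\begin{lem}\label{lem:savin}
Let $\mu$ be a smooth positive volume form, $u$ a smooth solution of (\ref{eq:MA}) on an open set $U$, and $K\subset U$ a compact set. For all $k$ and $\vep>0$ there is $\delta>0$ such that every smooth solution $v$ on $U$ with $|v-u|<\delta$ satisfies $\|v-u\|_{C^k(K)}<\vep$.
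\end{lem}
\proof We use Savin's theorem ([Sa], Theorem 1.1). Suppose that $G(M,x)$ is nondecreasing in the symmetric matrix $M$, that $G(0,x)=0$, and that $G$ is $C^2$ and uniformly elliptic for $\|M\|\leq\delta_0$ and $x$ in a closed ball. The theorem says that every solution of $G(D^2h,x)=0$ with $\sup|h|$ small enough has $C^{2,\alpha}$ norm at most $\delta_0$ on the concentric ball of half the radius.

In a coordinate ball let $g$ be the matrix of $\theta_u$. Then $h=v-u$ solves
$${\det}_+\big(g+(\pi^{-1}h_{j\bar l})\big)-\det g=0,$$
where $\det_+$ is the determinant on semipositive matrices and is zero on all others. This equation has the required form. Once $h$ is small in $C^{2,\alpha}$, Schauder estimates bound all its derivatives on a smaller ball, and interpolation with $\sup|h|<\delta$ finishes the proof. \fin

The last lemma says that a holomorphically convex set can be enlarged, without touching it, to one of almost full measure. Sets of this kind are familiar from the construction of holomorphic functions with wild boundary behaviour (compare [Ch-Ko]).

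\begin{lem}\label{lem:fill}
Let $K\subset Q$ be nonempty holomorphically convex compact sets, $\mu$ a finite positive measure on $Q$, and $\eta>0$. There is a compact set $L\subset Q\sm K$ such that $K\cup L$ is holomorphically convex and $\mu(Q\sm(K\cup L))<\eta$.
\end{lem}
\proof The set $Q\sm K$ is covered by countably many sets $\{|f|>1\}$ with $f\in\Oc(X)$ and $|f|<1$ on $K$. Hence there are finitely many such functions $f_1,\dots,f_m$ for which $P:=\{x\in Q\,;\,\max_i|f_i(x)|\leq1\}$ satisfies $\mu(P\sm K)<\eta/2$. After multiplying each $f_i$ by a constant of modulus one, we may assume that $\mu$ puts no mass on $\{f_i\in\,]1,+\infty[\,\}$.

Take $R>2$ larger than every $\max_Q|f_i|$. For small $\delta>0$ the compact set
$$E_\delta:=\{|\zeta|\leq1\}\cup\{re^{it}\,;\,1+\delta\leq r\leq R,\ \delta\leq t\leq2\pi-\delta\}$$
has connected complement in $\C$, so it is polynomially convex. Therefore $M:=\{x\in Q\,;\,f_i(x)\in E_\delta\ \text{for all }i\}$ is holomorphically convex. For $\delta$ small we have $\mu(Q\sm M)<\eta/2$. The set $P$ is open and closed in $M$, so $L:=M\sm P$ is compact.

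The hull of $K\cup L$ lies in $M=P\cup L$. Given $x\in P\sm K$, choose $g\in\Oc(X)$ with $\max_K|g|<1<|g(x)|$. By (c) we can approximate on $M$ the function which equals $g$ near $P$ and $0$ near $L$. Hence $x$ is not in the hull of $K\cup L$. \fin

\section{Holomorphic maps with few zeros}

In this section $E$ is a hermitian holomorphic line bundle on $X$ and $\theta$ is its Chern form. Thus $\theta+dd^c\log|s|$ is the current of integration on the divisor of a holomorphic section $s$. For an $n$-tuple $F=(F_1,\dots,F_n)$ of holomorphic sections of $E^N$ we put
$$W_F:=\frac1N\log|F|,\qquad|F|^2=|F_1|^2+\dots+|F_n|^2.$$
This function is $\theta$-psh. Where $F\neq0$ it is smooth, and $N\theta_{W_F}$ is the pull-back of the Fubini-Study form of $\mathbb P^{n-1}$. Hence
\begin{equation}
\theta_{W_F}^n=0\quad\text{on }\{F\neq0\}.
\label{eq:max}
\end{equation}

\begin{lem}\label{lem:n}
Let $\phi$ be a continuous $\theta$-psh function on $X$, let $B\subset X$ be compact, and let $S\subset B$ be a compact smooth real hypersurface. For every $\delta>0$ there are $N\geq1$ and $F\in H^0(X,E^N)^n$ such that
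$$W_F<\phi+\delta\ \text{ on }B,\qquad W_F>\phi-\delta\ \text{ on }S.$$
\end{lem}
\proof 1) We first allow any number of sections, as in Bremermann's theorem [Br]. The total space $E^*$ of the dual bundle is Stein, and the function $\Psi(\xi):=|\xi|e^{\phi(x)}$, $\xi\in E_x^*$, is continuous and psh on it. Sections of $E^k$ are the holomorphic functions on $E^*$ which are homogeneous of degree $k$ on the fibres. Put $\tau:=\delta/2$ and $A:=\{\xi\in E^*|_B\,;\,\Psi(\xi)\leq e^{-\tau}\}$.

Fix $x\in B$ and $\xi\in E_x^*$ with $\Psi(\xi)=1$. We claim that some homogeneous holomorphic function $s$ satisfies $\max_A|s|<|s(\xi)|$. Suppose not, and put $t=e^{-\tau/2}$. Expanding $G\in\Oc(E^*)$ in homogeneous terms and using Cauchy's inequalities, we get $|G(t\xi)|\leq(1-t)^{-1}\max_A|G|$. Applied to the powers of $G$, this puts $t\xi$ in the hull of $A$. That contradicts (a), since $\Psi(t\xi)>e^{-\tau}$.

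The degree $k$ of $s$ is positive, because $A$ contains the zero vector of $E^*_x$. Normalize $s$ so that $\max_A|s|\leq1<|s(\xi)|$. As a section of $E^k$ it then satisfies $k^{-1}\log|s|\leq\phi+\tau$ on $B$ and $k^{-1}\log|s|>\phi$ near $x$. We cover $B$ by finitely many of these neighbourhoods and take suitable powers. This gives sections $s_1,\dots,s_m$ of one bundle $E^{N_0}$ such that
\begin{equation}
\phi<N_0^{-1}\log\sigma\leq\phi+\delta/2\ \text{ on }B,\qquad\text{where }\sigma:=\max_j|s_j|.
\label{eq:brem}
\end{equation}

2) We now reduce the number of sections to $n$. Let $k$ be a large integer and put
$$F_i:=\sum_{j=1}^ma_{ij}s_j^k,\qquad1\leq i\leq n,$$
where the $a_{ij}$ are independent and uniformly distributed in the unit disc. The function $G:=|F|/\sigma^k$ is at most $m\sqrt n$ on $B$.

Write $s_j=f_je$ in a local frame $e$. The functions $f_j/\max_l|f_l|$ are Lipschitz and of modulus at most one. Hence $G$ is Lipschitz on $S$ with constant $C_1k$, where $C_1$ is independent of $k$ and of the $a_{ij}$.

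Fix $x\in S$ and choose $j$ with $|s_j(x)|=\sigma(x)$. Conditioning on all coefficients other than $a_{1j},\dots,a_{nj}$, we see that the probability of $G(x)\leq t$ is at most $t^{2n}$. Take $t=k^{-2n}$. Since $S$ has real dimension $2n-1$, it has a $t/(2C_1k)$-net with at most $C_2(k/t)^{2n-1}$ points. The probability that $G\leq t$ at some point of the net is at most
$$C_2(k/t)^{2n-1}t^{2n}=C_2/k.$$
So for $k>C_2$ there is a choice of coefficients with $G\geq k^{-2n}/2$ on $S$. With $N=kN_0$ and $k$ large, the lemma follows from (\ref{eq:brem}). \fin

\begin{lem}\label{lem:zeros}
Let $L\subset X$ be a holomorphically convex compact set and $F$ an $n$-tuple of holomorphic sections of $E$ near $L$. Then $F$ is a uniform limit on $L$ of $n$-tuples of global holomorphic sections which have no common zero in $X\sm L$.
\end{lem}
\proof By (c) we may assume that $F$ is defined on $X$. The bundle $E$ is generated by finitely many global sections. We add to each $F_i$ a small generic linear combination of them. By Sard's theorem we may then assume that both $F$ and $(F_1,\dots,F_{n-1})$ are transverse to the zero section. Thus
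$$C:=\{F_1=\dots=F_{n-1}=0\}$$
is a smooth closed curve without compact components, and $F_n|_C$ has only simple zeros. Let $Z$ be the set of those zeros which lie outside $L$. It is closed and discrete, and we may assume that it is not empty.

By (b) there is an exhaustion $\rho$ with $\rho<0$ on $L$ and $\rho>0$ on $Z$. We may assume that $0$ is a regular value of $\rho|_C$. Put $U:=\{\rho<0\}$ and $M:=C\cap\{\rho\leq0\}$.

We first work on $C$. By the Weierstrass theorem for open Riemann surfaces there is $q\in\Oc(C)$ whose zeros are simple and are exactly the points of $Z$. By the maximum principle, no component of $C\sm M$ is relatively compact in $C$. Hence $H^2(C,M;\Z)=0$, and the restriction $H^1(C,\Z)\to H^1(M,\Z)$ is onto. Since $H^1(C,\Oc)=0$, every class in $H^1(C,\Z)$ is the class of a holomorphic function without zeros. After dividing $q$ by such a function, we therefore have $q=e^g$ near $M$ with $g$ holomorphic. By the Behnke-Stein theorem, $g$ is a uniform limit on $M$ of functions $g_j\in\Oc(C)$. The sections
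$$h_j:=\frac{e^{g_j}}{q}\,F_n-F_n\in H^0(C,E)$$
tend to zero uniformly on $M$, and $F_n+h_j$ has no zero in $C\sm L$.

It remains to extend $h_j$ to $X$ while keeping it small on $L$. The restriction $H^0(U,E)\to H^0(C\cap U,E)$ is a surjection of Fr\'echet spaces, hence an open map. So there are $H_j'\in H^0(U,E)$ which equal $h_j$ on $C\cap U$ and tend to zero uniformly on $L$. Let $H_j''\in H^0(X,E)$ be any extension of $h_j$. Then $H_j'-H_j''$ vanishes on $C\cap U$. By (c) it can be approximated on $L$ by global sections vanishing on $C$. Adding such an approximant to $H_j''$, we obtain $H_j\in H^0(X,E)$ with $H_j=h_j$ on $C$ and $H_j\to0$ uniformly on $L$. The $n$-tuples $(F_1,\dots,F_{n-1},F_n+H_j)$ have the required properties. \fin

\section{Global extension of plurisubharmonic functions with small Monge-Amp\`ere mass}

We call $\theta$ {\it rational} if a positive integer multiple of it is the Chern form of a hermitian holomorphic line bundle. The form $\theta=0$ is rational.

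\begin{thm}\label{thm:ext}
Let $\theta$ be rational and let $K\subset X$ be a nonempty holomorphically convex compact set. Let $u$ be a continuous $\theta$-psh function on an open set $U\supset K$, and let $\vep>0$. Then there is a continuous $\theta$-psh function $\psi$ on $X$ such that

$(i)$ $\psi=u$ in a neighbourhood of $K$,

$(ii)$ outside a compact subset of $U$, $\psi$ is smooth and $\theta_\psi^n=0$,

$(iii)$ $\int_{X\sm K}\theta_\psi^n<\vep$.
\end{thm}
\proof Multiplying $\theta$ and $u$ by an integer, we may assume that $\theta$ is the Chern form of a line bundle $E$. Shrinking $U$, we may assume that $\int_{U\sm K}\theta_u^n<\vep/2$. By (b) there is an exhaustion $\rho$ such that $\rho<-1$ on $K$, $\{\rho\leq4\}\subset U$, and $1$ is a regular value. For $\delta>0$ put $\phi:=u+2\delta(\rho-1)$. We fix $\delta$ so small that
\begin{equation}
\int_{\{\rho\leq3\}}\theta_\phi^n<\int_K\theta_u^n+\vep.
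\label{eq:mass}
\end{equation}

Apply Lemma \ref{lem:n} on the Stein manifold $Y:=\{\rho<4\}$ to the function $u+\delta\rho$, with $B=\{\rho\leq3\}$ and $S=\{\rho=1\}$. We get $F\in H^0(Y,E^N)^n$ such that $W:=W_F$ satisfies
$$W<u\ \text{ on }\{\rho\leq-1\},\qquad W>u=\phi\ \text{ on }\{\rho=1\},\qquad W<\phi\ \text{ on }\{\rho=3\}.$$
Hence the function
$$g:=\begin{cases}\max(u,W)&\text{on }\{\rho\leq1\},\\ \max(\phi,W)&\text{on }\{1\leq\rho\leq3\},\\ \phi&\text{on }\{3\leq\rho<4\}\end{cases}$$
is continuous and $\theta$-psh on $Y$. It differs from $\phi$ only on a compact subset of $\{\rho<3\}$. By Stokes' theorem and (\ref{eq:mass}),
\begin{equation}
\int_{\{\rho\leq1\}}\theta_g^n\leq\int_{\{\rho\leq3\}}\theta_g^n=\int_{\{\rho\leq3\}}\theta_\phi^n<\int_K\theta_u^n+\vep.
\label{eq:mass2}
\end{equation}

Choose $c\in\,]1,2[$ such that $W>\phi\geq u$ on $\{1\leq\rho\leq c\}$. Then $g=\max(u,W)$ on $L:=\{\rho\leq c\}$. By Lemma \ref{lem:zeros}, applied to $E^N$, there are $F^{(j)}\in H^0(X,E^N)^n$ which converge to $F$ uniformly on $L$ and have no zero outside $L$. Put $W_j:=W_{F^{(j)}}$. For large $j$ we have $W_j<u$ on $\{\rho\leq-1\}$ and $W_j>u$ on $\{1\leq\rho\leq c\}$. In particular $F^{(j)}$ has no zero in $\{\rho\geq1\}$. Define
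$$\psi_j:=\max(u,W_j)\ \text{ on }L,\qquad\psi_j:=W_j\ \text{ on }\{\rho\geq1\}.$$
This is a continuous $\theta$-psh function on $X$, and it equals $u$ on $\{\rho<-1\}$. By (\ref{eq:max}) it satisfies $(ii)$ outside $\{\rho\leq1\}$.

Finally $\psi_j\to g$ uniformly on $L$, so $\theta_{\psi_j}^n\to\theta_g^n$ weakly on $\{\rho<c\}$. By (\ref{eq:mass2}),
$$\limsup_j\int_X\theta_{\psi_j}^n=\limsup_j\int_{\{\rho\leq1\}}\theta_{\psi_j}^n<\int_K\theta_u^n+\vep.$$
Since $\theta_{\psi_j}^n=\theta_u^n$ on $K$, the function $\psi=\psi_j$ satisfies $(iii)$ for $j$ large. \fin

\section{Global solutions with prescribed smooth volume form}

In this section $\theta$ is an arbitrary smooth closed real $(1,1)$-form and $\mu$ is a smooth positive volume form on $X$. By a {\it solution} we mean a smooth function satisfying (\ref{eq:MA}).

\begin{prop}\label{prop:step}
Let $\W$ be a regular domain, $K\subset\W$ a holomorphically convex compact set and $u$ a solution near $K$. For all $k$ and $\vep>0$ there is a solution $v$ on $\W$ with $\|v-u\|_{C^k(K)}<\vep$.
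\end{prop}
\proof By (D1) there is a solution $v_0$ on $\W$, so we may assume that $K$ is not empty. By (a) and (b) we can choose a holomorphically convex compact neighbourhood $K'\subset\W$ of $K$ near which $u$ is defined. Choose an open set $U'$ with $K\subset U'\Subset\mathrm{int}\,K'$. By Lemma \ref{lem:savin} it is enough to find solutions on $\W$ which are uniformly close to $u$ on $U'$. Write $\W=\{\rho<c\}$ and fix a small $\eta>0$.

\medskip
1) {\it A solution on a set of almost full measure.} Apply Lemma \ref{lem:fill} to $K'$ and $Q=\{\rho\leq c'\}$, with $c'<c$ close to $c$. We obtain a compact set $L\subset\W\sm K'$ such that
$$M:=K'\cup L\ \text{ is holomorphically convex},\qquad\mu(\W\sm M)<\eta.$$
Let $u_0$ be equal to $u$ near $K'$ and to $v_0$ near $L$. It is a solution on an open set $U$ with $M\subset U\subset\W$.

\medskip
2) {\it A rational form close to $\theta$.} Let $X'\Supset\W$ be a larger regular domain. It is Stein, and $H^2(X',\R)$ is spanned by finitely many integral classes. By (d) we can write $\theta=\sum a_i\theta_i+dd^cg$ on $X'$, where the $a_i$ are real and the $\theta_i$ are Chern forms. Given $\kappa>0$, choose rational numbers $r_i$ so close to $a_i$ that the form
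$$\theta':=\sum r_i\theta_i+dd^c(g+\kappa\rho_\W),$$
which is rational on $X'$, satisfies
\begin{equation}
\theta\leq\theta'\leq\theta+2\kappa\,dd^c\rho_\W\quad\text{on }\ove\W.
\label{eq:rat}
\end{equation}
Then $u_0$ is $\theta'$-psh and $(\theta'+dd^cu_0)^n\geq\mu$ on $U$. We take $\kappa<\eta$ so small that $\int_M(\theta'+dd^cu_0)^n<\mu(M)+\eta$.

\medskip
3) {\it An approximate solution on $\W$.} Theorem \ref{thm:ext}, applied on $X'$, gives a continuous $\theta'$-psh function $\psi$ which equals $u_0$ near $M$, is smooth near $\partial\W$, and has Monge-Amp\`ere mass less than $\eta$ outside $M$. Thus, on $\W$,
\begin{equation}
{\bf 1}_M\,\mu\leq(\theta'+dd^c\psi)^n\leq\mu+\nu,\qquad\text{with }\nu\geq0,\ \nu(\W)<2\eta.
\label{eq:approx}
\end{equation}
By (D1) there is a solution $v\in C^\infty(\ove\W)$ with $v=\psi$ on $\partial\W$. We have no bound for $\psi$ outside $M$, but the next two estimates do not require one.

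\medskip
4) {\it Lower bound.} By Lemma \ref{lem:small} there is a continuous psh function $w$ on $\W$ with
$$(dd^cw)^n\geq{\bf 1}_{\W\sm M}\,\mu,\qquad-\gamma(\eta)\leq w\leq0,$$
where $\gamma(\eta)\to0$ as $\eta\to0$ and $\gamma$ depends only on $\W$ and $\mu$. Put $a:=\psi+2\kappa\rho_\W+w$. By (\ref{eq:rat}) we have $\theta_a\geq(\theta'+dd^c\psi)+dd^cw$. So $a$ is $\theta$-psh, and (\ref{eq:approx}) gives $\theta_a^n\geq\mu=\theta_v^n$ on $\W$. Since $a\leq\psi$, Lemma \ref{lem:comp} yields $a\leq v$. Therefore
$$v\geq u-2\eta-\gamma(\eta)\quad\text{on }K'.$$

5) {\it Upper bound.} By (\ref{eq:rat}), $v$ is $\theta'$-psh and $(\theta'+dd^cv)^n\geq\mu$. We apply Lemma \ref{lem:comp} with the form $\theta'$, $a=v$ and $b=\psi$. By (\ref{eq:approx}),
$$\int_{K'}(v-u)^+dV\leq(V(\W)+1)(2\eta)^{1/n}.$$
Cover $\ove{U'}$ by finitely many coordinate charts contained in $K'$, in each of which $\theta=dd^c\varphi$. For $x\in U'$ and small $r>0$, the mean value inequality for the psh function $v+\varphi$ gives
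$$v(x)-u(x)\leq\mathop{\mathrm{osc}}_{B(x,r)}(u+\varphi)+Cr^{-2n}\eta^{1/n},$$
where $C$ is independent of $x$, $r$ and $\eta$. Choosing first $r$ and then $\eta$, we make $\sup_{U'}|v-u|$ as small as we wish. \fin

We come to the main theorem.

\begin{thm}\label{thm:main}
Let $X$ be a Stein manifold, $\theta$ a smooth closed real $(1,1)$-form and $\mu$ a smooth positive volume form on $X$. Then there is $v\in C^\infty(X)$ with
$$\theta+dd^cv>0,\qquad(\theta+dd^cv)^n=\mu\quad\text{on }X.$$
Moreover, let $u$ be a smooth solution of the same problem near a holomorphically convex compact set $K$. Then for all $k$ and $\vep>0$ one can choose $v$ with $\|v-u\|_{C^k(K)}<\vep$.
\end{thm}
\proof The first assertion is the case $K=\emptyset$ of the second. Choose regular domains $\W_1\Subset\W_2\Subset\cdots$ with union $X$ and $K\subset\W_1$. Their closures are holomorphically convex. By Proposition \ref{prop:step} we find successively solutions $v_j$ on $\W_{j+1}$ such that
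$$\|v_1-u\|_{C^k(K)}<\vep/2,\qquad\|v_{j+1}-v_j\|_{C^{k+j}(\ove\W_j)}<2^{-j-1}\vep.$$
They converge in $C^\infty_{loc}(X)$ to a function $v$ with $\|v-u\|_{C^k(K)}<\vep$, $\theta_v\geq0$ and $\theta_v^n=\mu$. Since $\mu>0$, we have $\theta_v>0$. \fin

\begin{cor}\label{cor:calabi}
Let $X$ be a Stein manifold and $\gamma$ a smooth closed real $(1,1)$-form representing $2\pi c_1(X)$ in $H^2(X,\R)$. Then every class in $H^2(X,\R)$ contains a K\"ahler form whose Ricci form is $\gamma$. In particular, $X$ carries a Ricci-flat K\"ahler metric if and only if $c_1(X)=0$ in $H^2(X,\R)$.
\end{cor}
\proof The Ricci form of a K\"ahler form $\omega$ is $-i\partial\bar\partial\log\omega^n$. It depends only on the volume form and represents $2\pi c_1(X)$. Let $\mu_0$ be any smooth positive volume form. By (d) we have $\gamma+i\partial\bar\partial\log\mu_0=i\partial\bar\partial g$ for a smooth real function $g$, and the given class contains a closed real $(1,1)$-form $\theta$. Apply Theorem \ref{thm:main} with $\mu=e^{-g}\mu_0$. \fin

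For instance, every closed smooth complex hypersurface of $\C^{n+1}$, algebraic or not, carries a Ricci-flat K\"ahler metric.

\section{Global solutions and subextensions for measures vanishing on pluripolar sets}

We now take for $X$ a pseudoconvex domain $D\subset\C^n$, possibly unbounded, and $\theta=0$.

We recall Cegrell's classes on a bounded hyperconvex domain $\W$ ([Ce 1]). The class $\E_0(\W)$ consists of the bounded psh functions with zero boundary values and finite Monge-Amp\`ere mass. The class $\F(\W)$ consists of the decreasing limits of sequences in $\E_0(\W)$ with bounded masses. Its subclass $\F^a(\W)$ is formed by the functions whose Monge-Amp\`ere measure vanishes on pluripolar sets. The class $\E(\W)$ consists of the negative psh functions which agree locally with functions of $\F(\W)$. For an open set $U$, let $\D(U)$ be the set of psh functions which, near each point and up to an additive constant, belong to the class $\E$ of a small ball. This is the domain of definition of the Monge-Amp\`ere operator ([Bl 2]).

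We use the following known results. For a regular domain they are applied on each component.

\medskip\noindent
(C1) The set $\D(U)$ is a convex cone. It contains the locally bounded psh functions and all psh majorants of its elements. The negative elements of $\D(\W)$ are those of $\E(\W)$. The Monge-Amp\`ere operator is local and multilinear on $\D(U)$, and continuous under decreasing limits ([Ce 1], [Bl 2]). If $u\in\D(U)$ and $h$ is psh, then $(dd^c\max(u,h))^n=(dd^cu)^n$ on $\{u>h\}$ ([Kh-Hi], Theorem 4.1).

\noindent
(C2) If negative psh functions $u_j$ have a common minorant in $\E(\W)$ and converge in capacity to a psh function $u$, then $(dd^cu_j)^n\to(dd^cu)^n$ weakly ([Ce 2]).

\noindent
(C3) Put $\|w\|_\W:=\big(\int_\W(dd^cw)^n\big)^{1/n}$ for $w\in\F(\W)$. If $w\leq w'$, then $\|w'\|_\W\leq\|w\|_\W$. If $\sum\|w_j\|_\W<+\infty$, then $\sum w_j\in\F(\W)$ and $\|\sum w_j\|_\W\leq\sum\|w_j\|_\W$ ([Ce 1], section 5).

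\noindent
(C4) A finite positive measure on $\W$ which vanishes on pluripolar sets has the form $f(dd^c\phi)^n$ with $\phi\in\E_0(\W)$ and $f\geq0$. It is the Monge-Amp\`ere measure of a function in $\F^a(\W)$. If $\varphi\in\F^a(\W)$, $v\in\E(\W)$ and $(dd^cv)^n\geq(dd^c\varphi)^n$, then $v\leq\varphi$ ([Ce 1], section 5).

\noindent
(C5) On a regular domain, the Dirichlet problem with continuous boundary values has a bounded psh solution whenever it has a bounded psh subsolution with these boundary values ([Ko 1]).

\begin{lem}\label{lem:loc}
Let $\W'\subset\W$ be regular domains and $\omega\Subset\W'$ an open set. There is a constant $C$ such that every $w\in\F(\W)$ agrees on $\omega$ with a function $\tilde w\in\F(\W')$ satisfying $\|\tilde w\|_{\W'}\leq C\|w\|_\W$.
\end{lem}
\proof Let $\tilde w$ be the largest nonpositive psh function on $\W'$ which is at most $w$ on $\omega$. Since $w\in\E(\W')$, Proposition 2.2 of [Ce-Ko-Ze] shows that $\tilde w\in\F(\W')$ and $\tilde w=w$ on $\omega$. The map $w\mapsto\tilde w$ is increasing and positively homogeneous. If no constant $C$ existed, there would be functions $w_j$ with $\|w_j\|_\W\leq2^{-j}$ and $\|\tilde w_j\|_{\W'}\geq j$. But then $\Phi:=\sum w_j\in\F(\W)$ and $\tilde\Phi\leq\tilde w_j$, so $\|\tilde\Phi\|_{\W'}\geq j$ for all $j$. This is impossible. \fin

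In the next two statements $\mu$ is a positive Radon measure on $D$ which vanishes on pluripolar sets. A {\it solution} on an open set $U$ is now a function $u\in\D(U)$ with $(dd^cu)^n=\mu$.

\begin{prop}\label{prop:step2}
Let $\W\Subset D$ be a regular domain, $K\subset\W$ a holomorphically convex compact set and $u$ a solution near $K$. For every $\vep>0$ there are a solution $v$ on $\W$ and a function $w\in\F(\W)$ such that
$$\|w\|_\W<\vep,\qquad v\geq u+w\ \text{ on }K,\qquad\int_K|v-u|\,d\lambda<\vep.$$
\end{prop}
\proof By (C4) there is a solution on $\W$, so we may assume that $K$ is not empty. Fix $\eta>0$. As in step 1 of Proposition \ref{prop:step}, we find a holomorphically convex compact set $M\supset K$ with $\mu(\W\sm M)<\eta$, and a solution $u_0$ on an open set $U$, $M\subset U\subset\W$, which equals $u$ near $K$.

\medskip
1) {\it A bounded approximate solution.} Choose an exhaustion $\rho$ with $\rho<0$ on $M$ and $\{\rho\leq2\}\subset U$, and put $P:=\{\rho\leq1\}$. Since $\mu(P)<\mu(M)+\eta$, we can fix $\delta>0$ with
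$$\int_P(dd^c(u_0+\delta\rho))^n<\mu(M)+\eta.$$
Let $u_k\searrow u_0$ be the standard regularizations on $\{\rho<2\}$. The sets $\{x\in M\,;\,u_0>u_k+\delta\rho\}$ increase to $M\cap\{u_0>-\infty\}$, which has full $\mu$-measure in $M$. So we can fix $k$ such that, with $G:=\{x\in M\,;\,u_0>u_k+\delta\rho\}$,
$$\int_P(dd^c(u_k+\delta\rho))^n<\mu(M)+\eta,\qquad\mu(M\sm G)<\eta,\qquad\int_K(u_k-u)\,d\lambda<\eta.$$
By Theorem \ref{thm:ext} there is a continuous psh function $\psi_0$ on $D$ which equals $u_k+\delta\rho$ near $P$ and has total mass less than $\mu(M)+2\eta$. Since $\psi_0>u_0$ on $\{0<\rho<1\}$, we may define
$$\psi:=\max(u_0,\psi_0)\ \text{ on }\{\rho<1\},\qquad\psi:=\psi_0\ \text{ on }\{\rho>0\}.$$
This function is psh and locally bounded on $D$. By Stokes' theorem it has the same total mass as $\psi_0$. By (C1) we have $(dd^c\psi)^n=\mu$ on $G$. Hence
\begin{equation}
\int_{\W\sm G}(dd^c\psi)^n<3\eta,\qquad\mu(\W\sm G)<2\eta,\qquad u\leq\psi\leq u_k\ \text{ on }K.
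\label{eq:G}
\end{equation}

2) {\it Correction.} By (C4) we can write $\mu=f(dd^c\phi)^n$ on $\W$. Put $\mu_l:=\min(f,l)(dd^c\phi)^n$. By (C5) there are bounded psh functions $v_l$ and $w_l$ on $\W$, with boundary values $\psi_0$ and $0$ respectively, such that
$$(dd^cv_l)^n=\mu_l,\qquad(dd^cw_l)^n={\bf 1}_{\W\sm G}\,\mu_l.$$
Indeed $\psi_0+l^{1/n}\phi$ and $l^{1/n}\phi$ are subsolutions. By Lemma \ref{lem:comp} both sequences decrease, and $v_l\geq\psi+w_l$. Therefore $w:=\lim w_l$ belongs to $\F(\W)$, with $\|w\|_\W^n\leq2\eta$, and $v:=\lim v_l$ satisfies $v\geq\psi+w$. By (C1), $v$ is a solution on $\W$. By (\ref{eq:G}), $v\geq u+w$ on $K$.

Now apply Lemma \ref{lem:comp} to the pairs $(a,b)=(v_l,\psi)$ and $(a,b)=(0,w_l)$, and let $l\to+\infty$. By (\ref{eq:G}) we get
$$\int_\W|v-\psi|\,d\lambda\leq\int_\W(v-\psi)^+d\lambda+\int_\W|w|\,d\lambda\leq C\eta^{1/n},$$
where $C$ depends only on $\W$. Since $\int_K|\psi-u|\,d\lambda<\eta$, it suffices to take $\eta$ small. \fin

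\begin{thm}\label{thm:meas}
Let $D\subset\C^n$ be a pseudoconvex domain and $\mu$ a positive Radon measure on $D$ which vanishes on pluripolar sets.

$(i)$ There is $v\in\D(D)$ with $(dd^cv)^n=\mu$. If $u$ is a solution near a holomorphically convex compact set $K$ and $\vep>0$, one can choose $v$ with $\int_K|v-u|\,d\lambda<\vep$.

$(ii)$ Suppose that $\mu$ has a density in $L^p_{loc}(D)$ for some $p>1$. Then $v$ can be chosen continuous, and if $u$ is continuous one can also require $|v-u|<\vep$ on $K$.
\end{thm}
\proof $(i)$ Choose regular domains $\W_1\Subset\W_2\Subset\cdots$ with union $D$ and $K\subset\W_1$. By Proposition \ref{prop:step2} we find successively solutions $v_j$ on $\W_{j+1}$ and functions $w_j\in\F(\W_{j+2})$ such that $\int_K|v_1-u|\,d\lambda<\vep/2$ and
$$v_{j+1}\geq v_j+w_j\ \text{ on }\W_j,\qquad\int_{\W_j}|v_{j+1}-v_j|\,d\lambda<2^{-j-1}\vep.$$
By Lemma \ref{lem:loc} we can take $w_j$ so small that, for each $m\leq j$, it agrees on $\W_m$ with a function of $\F(\W_{m+1})$ of norm at most $2^{-j}$. The sequence $(v_j)$ converges in $L^1_{loc}(D)$ to a psh function $v$, and $\int_K|v-u|\,d\lambda<\vep$.

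Fix $m$, and for $j\geq m$ put $\sigma_j:=\sum_{i\geq j}w_i$ on $\W_m$. By (C3), $\sigma_j\in\D(\W_m)$. Since $\sigma_m$ is finite almost everywhere, $\sigma_j$ increases to $0$ almost everywhere. On $\W_m$ we have
$$v_m+\sigma_m\leq v_j+\sigma_j\leq v_j\leq\big(\sup_{i\geq j}v_i\big)^*.$$
The sequence $v_j+\sigma_j$ increases to $v$ almost everywhere, and the right hand side decreases to $v$. Monotone sequences of psh functions converge in capacity, so $v_j\to v$ in capacity. Moreover the $v_j$ are locally uniformly bounded above, and have the common minorant $v_m+\sigma_m\in\D(\W_m)$. By (C1) and (C2), applied on small balls, $v\in\D(\W_m)$ and $(dd^cv)^n=\lim(dd^cv_j)^n=\mu$ on $\W_m$.

$(ii)$ In the proof of Proposition \ref{prop:step} take $\theta=\theta'=0$ and $\kappa=0$, and use (D2) in place of (D1). Steps 1 to 5 then use only the continuity of $u$ and Lemmas \ref{lem:comp}, \ref{lem:small} and \ref{lem:fill}, together with Theorem \ref{thm:ext}. They give continuous solutions on any regular domain containing $K$ which are uniformly close to $u$ on $K$. Iterating as in Theorem \ref{thm:main}, we get solutions which converge locally uniformly on $D$, and their limit is a solution. \fin

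For $\mu=0$, part $(ii)$ says that a continuous maximal psh function near a polynomially convex compact set is a uniform limit on that set of entire maximal psh functions. Part $(i)$ gives subextensions with prescribed Monge-Amp\`ere measure.

\begin{cor}
Let $D$ be pseudoconvex, $\W\Subset D$ hyperconvex and $\varphi\in\F^a(\W)$. Let $\mu$ be a positive Radon measure on $D$ which vanishes on pluripolar sets and satisfies $\mu\geq(dd^c\varphi)^n$ on $\W$. Then there is $v\in\D(D)$ with $v\leq\varphi$ on $\W$ and $(dd^cv)^n=\mu$ on $D$.
\end{cor}
\proof Take a solution $v$ from Theorem \ref{thm:meas} and subtract a constant so that $v<0$ on $\W$. Then $v\in\E(\W)$, and $v\leq\varphi$ by (C4). \fin

For $D=\C^n$ and $\mu={\bf 1}_\W(dd^c\varphi)^n$ this should be compared with Theorem 5.3 of [Ce-Ko-Ze]. Here the Monge-Amp\`ere measure of the subextension is defined locally, but we lose the logarithmic growth.

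Finally we show that pseudoconvexity is necessary.

\begin{thm}
For a domain $D\subset\C^n$, $n\geq2$, the following properties are equivalent:

$(i)$ $D$ is pseudoconvex,

$(ii)$ every smooth positive volume form on $D$ is the Monge-Amp\`ere measure of a smooth psh function,

$(iii)$ every positive Radon measure on $D$ which vanishes on pluripolar sets is the Monge-Amp\`ere measure of a function in $\D(D)$.
\end{thm}
\proof By Theorems \ref{thm:main} and \ref{thm:meas}, $(i)$ implies $(ii)$ and $(iii)$. Suppose that $D$ is not pseudoconvex. We construct a smooth positive volume form $\mu$ for which there is no solution in $\D(D)$.

Since the continuity principle fails in $D$ (see [Kr], Theorem 3.3.5), there are closed analytic discs $\Delta_j\subset D$ with boundaries in a fixed compact set $K\subset D$, and points $a_j\in\Delta_j$ which leave every compact subset of $D$. Fix $r_0\in\,]0,1[$ such that $K':=K+\ove B(0,r_0)\subset D$. Choose $0<r_j<\min(r_0,\frac12\mathrm{dist}(\Delta_j,\partial D))$ and put
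$$G_j:=\Delta_j+B(0,r_j),\qquad B_j:=B(a_j,r_j)\subset G_j.$$
Let $h_j$ be the relative extremal function of $B(a_j,r_j/2)$ in $G_j$. Since $G_j$ is connected, $h_j<0$ everywhere. Hence $c_j:=\int_{G_j\cap K'}|h_j|\,d\lambda>0$. Define $A_j$ by $\frac34A_jr_j^2c_j=j$. The balls $B_j$ form a locally finite family in $D$, so there is a smooth positive volume form $\mu$ with $\mu\geq(A_j\,dd^c|z|^2)^n$ on $B_j$ for all $j$.

Suppose that $v\in\D(D)$ satisfies $(dd^cv)^n=\mu$. We may assume that $v<0$ on $K'$. By the maximum principle on the translates of $\Delta_j$, we have $v<0$ on $G_j$. By (C4), $v\leq A_j(|z-a_j|^2-r_j^2)$ on $B_j$. Therefore $v\leq\frac34A_jr_j^2h_j$ on $G_j$, and $\int_{K'}|v|\,d\lambda\geq j$ for all $j$. This contradicts the local integrability of $v$. \fin

\noindent{\bf Example:} We construct an entire solution of $\det(u_{j\bar l})=1$ whose translates approximate every local solution. This is in sharp contrast with the real equation.

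By separability there is a sequence $(u_j)$ of smooth psh solutions, with $u_j$ defined near $\ove B(0,r_j)$, having the following property. For every rational $r>0$, every smooth psh solution near $\ove B(0,r)$ is a $C^\infty$ limit of a subsequence along which $r_j=r$.

Start with $v_1=|z|^2$ and $R_1=1$. Given an entire solution $v_j$ and a radius $R_j$, choose $a_j$ with $|a_j|>R_j+r_j$. The union of the two disjoint balls $\ove B(0,R_j)$ and $\ove B(a_j,r_j)$ is polynomially convex. By Theorem \ref{thm:main} there is an entire solution $v_{j+1}$ which is within $2^{-j}$, in the $C^j$ norm, of $v_j$ on the first ball and of $u_j(\cdot-a_j)$ on the second. Put $R_{j+1}:=|a_j|+r_j+1$. The limit $v$ of the $v_j$ is an entire solution, and
$$\|v(\cdot+a_j)-u_j\|_{C^j(\ove B(0,r_j))}\leq2^{1-j}.$$
Every germ of a Ricci-flat K\"ahler metric is given, in suitable coordinates, by a solution of this equation. So the single Ricci-flat metric $dd^cv$ on $\C^n$ contains arbitrarily accurate copies of all such germs.

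\medskip
\noindent{\bf Remarks:} 1) The metrics of Corollary \ref{cor:calabi} cannot be complete in general. By Yau's Liouville theorem, a complete Ricci-flat K\"ahler manifold has no nonconstant bounded holomorphic function, which excludes all bounded domains.

\noindent 2) Our method gives no estimate of the growth of the solutions, because Lemma \ref{lem:zeros} gives none for $F$.

\noindent 3) We have not treated measures which charge pluripolar sets. It would be interesting to know whether, on a pseudoconvex domain, every measure which is locally a Monge-Amp\`ere measure is one globally.

\end{document}
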